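\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{introproblem}{Problem}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\erk}{\operatorname{erk}}

\title{The Antisymmetric State Costs One Ebit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the antisymmetric state on \(\C^d\otimes\C^d\) has entanglement cost exactly one ebit for every \(d\ge2\).
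This answers a question of Christandl, Schuch, and Winter, who obtained the lower bound \(\log_2(4/3)\) by linear programming.
More generally, tensoring any bipartite subspace with the antisymmetric subspace exactly halves the largest purity of a marginal, and every optimal vector is a product.
In the proof, a MacWilliams identity turns a bound on vectors into a copositive certificate, which we apply to the blocks of a larger state.
Consequently, the minimum output R\'enyi entropy of the antisymmetric channel is additive on tensor powers for \(0\le p\le2\), the largest range valid in all dimensions, and its classical capacity is \(\log_2(d/2)\).
The best fidelity with which \(n\) copies of the state can be prepared from \(n-2k\) ebits is at most \(2^{-k}\) and tends to this value as \(d\) grows.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The entanglement cost \(E_C\) of a bipartite state is the number of maximally entangled qubit pairs, or ebits, needed per copy to prepare many copies by local operations and classical communication~\cite{BDSW1996,HHT2001}. It is the regularization of the entanglement of formation \(E_F\), so its evaluation involves arbitrarily many copies at once. We evaluate it for the antisymmetric state in every dimension.

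For a pure state, the cost is the entropy of a marginal~\cite{BBPS1996}. For mixed states, Shor showed that additivity of \(E_F\) is equivalent to additivity of the minimum output entropy of channels~\cite{Shor2004}, and Hastings disproved the latter in 2009~\cite{Hastings2009}. Counterexamples are now available for every R\'enyi order~\cite{LLNW2026}. Additivity must therefore be decided family by family. Vidal, D\"ur, and Cirac proved it for states supported on certain subspaces~\cite{VDC2002}, and Dong et al.\ recently proved it for all states of two qubits~\cite{DongEtAl2026}.

Werner states are the states on \(\C^d\otimes\C^d\) that commute with \(U\otimes U\) for every unitary \(U\)~\cite{Werner1989}. They form a segment whose entangled endpoint is the antisymmetric state \(\alpha_d\), the normalized projection onto the antisymmetric subspace \(\Lambda_d\). Although \(E_F(\alpha_d)=1\), two copies of \(\Lambda_d\) violate several additivity statements. Vollbrecht and Werner showed this for the relative entropy of entanglement~\cite{VW2001}. Grudka, Horodecki, and Pankowski showed it for the minimum output R\'enyi entropy of each order \(p>2\) when \(d\) is large~\cite{GHP2010}.

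Shimono proved \(E_C(\alpha_d)\ge\log_2(d/(d-1))\)~\cite[Corollary~3.17]{Shimono2006}. Yura proved \(E_C(\alpha_3)=1\) in 2003~\cite{Yura2003}, and Matsumoto and Yura extended the result to \(d-1\) antisymmetric particles in dimension \(d\)~\cite{MY2004}. Christandl, Schuch, and Winter relaxed the largest purity of a marginal on \(\Lambda_d^{\otimes n}\) to a linear program and obtained
\[
E_C(\alpha_d)\ge\log_2\frac43\approx0.415
\]
for every \(d\)~\cite{CSW2010,CSW2012}. To our knowledge, this is the best published bound independent of \(d\). The lower bounds given by squashed entanglement and by the regularized relative entropy to states with positive partial transpose are only \(O(1/d)\)~\cite[Section~III]{CSW2012}. Fu, Gao, and Park recently obtained a sharp estimate on \(\Lambda_d^{\otimes2}\) for vectors of Schmidt rank two, in their solution of the two-copy distillability problem~\cite{FGP2026}. We neither use nor reproduce that estimate.

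We consider two problems. The first is raised in~\cite[Section~I]{CSW2012}.

\begin{introproblem}\label{prob:cost}
Decide whether \(E_C(\alpha_d)=1\) for every \(d\).
\end{introproblem}

The partial trace restricted to \(\Lambda_d\) is the antisymmetric channel. The example of~\cite{GHP2010} leaves the orders \(p\le2\) undecided.

\begin{introproblem}\label{prob:renyi}
Determine the orders \(p\) for which the minimum output R\'enyi entropy of the antisymmetric channel is additive on tensor powers in every dimension.
\end{introproblem}

Our approach can be phrased in the language of Misawa's extension of Delsarte theory~\cite{Delsarte1973} to the quantum association schemes of Gromada~\cite{Gromada2024,Misawa2026}. There a positive element \(\chi\) is described by its quadratic evaluations on an algebra of linear maps with two products, and these evaluations bound its effective size. On a matrix algebra, effective size is a constant multiple of inverse purity. Misawa's bounds use copositive maps, whose quadratic forms need only be nonnegative on positive elements~\cite[Section~3.3]{Misawa2026}.

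We take this cone on the whole algebra of maps. It then describes the largest purity of a subspace exactly, whereas the semidefinite relaxation behind the earlier linear program already loses for two copies (Remark~\ref{rem:lp}). The main step shows that a copositive certificate for a subspace \(K\) produces one for \(\Lambda_d\otimes K\).

\subsection{Contributions}

We solve both problems. The results are the following.
\begin{enumerate}
\item For every bipartite subspace, we characterize the largest purity of a marginal by copositivity and deduce a partial trace inequality for arbitrary operators on the subspace (Corollary~\ref{cor:certificate} and Theorem~\ref{thm:operators}).

\item Tensoring any bipartite subspace with \(\Lambda_d\) exactly halves this purity, and the optimal vectors are products (Theorem~\ref{thm:main}).

\item We have \(E_F(\alpha_d^{\otimes n})=n\) and \(E_C(\alpha_d)=1\) for all \(d\ge2\) and \(n\ge1\). Below this rate the fidelity decays exponentially, with an exponent that is optimal as \(d\to\infty\). Werner states near \(\alpha_d\) have cost near one, uniformly in \(d\) (Theorems~\ref{thm:cost} and~\ref{thm:fidelity}, and Corollary~\ref{cor:werner}).

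\item The answer to Problem~\ref{prob:renyi} is \(0\le p\le2\). At \(p=2\), additivity holds with an arbitrary second channel. The classical capacity of the antisymmetric channel is \(\log_2(d/2)\) (Theorem~\ref{thm:channel}).
\end{enumerate}

Section~\ref{sec:background} reduces the cost to a question about subspaces. Sections~\ref{sec:delsarte} and~\ref{sec:antisymmetric} answer that question without using any external result beyond linear algebra. Sections~\ref{sec:cost} and~\ref{sec:channel} give the consequences for states and channels.

\section{Entanglement cost and effective rank}\label{sec:background}

A lower bound on the entanglement of every vector in a subspace bounds the entanglement of formation of every state supported there. We express such bounds through effective rank.

All Hilbert spaces are complex and finite-dimensional, and logarithms have base two.
We write \(\dagger\) for the adjoint, \(\|\cdot\|_1\) for the trace norm, and \(\|\cdot\|_2\) for the norm of the inner product \(\langle a,b\rangle:=\Tr(a^\dagger b)\).
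The marginals of an operator \(a\) on \(X\otimes Y\) are
\[
a_X:=\Tr_Y a,\qquad a_Y:=\Tr_X a.
\]
For a state \(\rho\), put \(S_p(\rho):=(1-p)^{-1}\log\Tr\rho^p\), with the limiting values at \(p=0,1,\infty\).
This R\'enyi entropy is nonincreasing in \(p\), and \(S_1\) is the von Neumann entropy.

\begin{definition}
The entanglement of formation of a state \(\rho\) on \(X\otimes Y\) is
\[
E_F(\rho):=\min\sum_i\lambda_i\,S_1\bigl((x_ix_i^\dagger)_X\bigr),
\]
where the minimum is over convex decompositions \(\rho=\sum_i\lambda_ix_ix_i^\dagger\) with \(\|x_i\|=1\).
The entanglement cost \(E_C(\rho)\) is the infimum of the rates \(R\) for which local operations and classical communication (LOCC) convert \(\lfloor Rn\rfloor\) ebits into states \(\sigma_n\) with \(\|\sigma_n-\rho^{\otimes n}\|_1\to0\).
\end{definition}

Hayden, Horodecki, and Terhal~\cite{HHT2001} proved that
\begin{equation}\label{eq:regularization}
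E_C(\rho)=\lim_{n\to\infty}\frac1nE_F(\rho^{\otimes n}).
\end{equation}

A bipartite subspace is a nonzero subspace \(K\subseteq X\otimes Y\).
Given another one, \(K'\subseteq X'\otimes Y'\), we regard \(K\otimes K'\) as a subspace of \((X\otimes X')\otimes(Y\otimes Y')\).

\begin{definition}
The effective rank of a nonzero positive operator \(\chi\) and the minimum effective rank of a bipartite subspace \(K\) are
\[
\erk(\chi):=\frac{(\Tr\chi)^2}{\Tr\chi^2},
\qquad
\mu(K):=\min_{x\in K\setminus\{0\}}\erk\bigl((xx^\dagger)_X\bigr).
\]
A vector attaining the minimum is called optimal.
\end{definition}

For \(\chi\in M_D(\C)\), the effective size of~\cite[Section~3.2]{Misawa2026} is \(D\erk(\chi)\).
For a state, \(\erk(\rho)=2^{S_2(\rho)}\) is the inverse of the purity \(\Tr\rho^2\).
The following reduction is standard; see~\cite[Section~IV]{CSW2012}.

\begin{proposition}\label{prop:reduction}
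Every state \(\rho\) supported on a bipartite subspace \(K\) satisfies \(E_F(\rho)\ge\log\mu(K)\).
\end{proposition}

\begin{proof}
Every vector of positive weight in a decomposition of \(\rho\) lies in \(K\).
Its marginal satisfies \(S_1\ge S_2\ge\log\mu(K)\).
\end{proof}

Effective rank is multiplicative on tensor products of operators, so
\begin{equation}\label{eq:submultiplicative}
\mu(K\otimes K')\le\mu(K)\mu(K').
\end{equation}
To use \eqref{eq:regularization}, we need the reverse inequality, which fails for general subspaces~\cite{LLNW2026}.

\section{Delsarte theory for bipartite subspaces}\label{sec:delsarte}

The definition of \(\mu(K)\) concerns positive operators of rank one.
We extend it first to all positive operators and then to all operators.
Throughout this section, fix a bipartite subspace \(K\subseteq X\otimes Y\), and put
\[
A:=\End(K),\qquad A_+:=\{a^\dagger a:a\in A\}.
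\]
Elements of \(A\) are extended by zero on \(K^\perp\) when marginals are taken.

\subsection{Distributions and the MacWilliams identity}

Following~\cite[Section~3.2]{Misawa2026}, we describe \(\chi\in A_+\) by its distribution
\[
\End(A)\longrightarrow\C,\qquad w\longmapsto\langle\chi,w(\chi)\rangle,
\]
where we omit the normalizing factor \(1/\Tr\chi^2\).
Let \(I\) be the identity map of \(A\), and define \(J,w_X,w_Y\in\End(A)\) by
\[
J(a):=\Tr(a)1_A,\qquad
\langle a,w_X(b)\rangle:=\langle a_X,b_X\rangle,\qquad
\langle a,w_Y(b)\rangle:=\langle a_Y,b_Y\rangle.
\]
The values of the distribution at \(I,J,w_X,w_Y\) are \(\Tr\chi^2\), \((\Tr\chi)^2\), \(\Tr\chi_X^2\), and \(\Tr\chi_Y^2\), respectively.

\begin{definition}
The MacWilliams transform of \(w\in\End(A)\) is the map \(\widehat w\in\End(A)\) determined by
\begin{equation}\label{eq:transform}
\langle xu^\dagger,\widehat w(yv^\dagger)\rangle
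=\langle xy^\dagger,w(uv^\dagger)\rangle
\qquad(x,y,u,v\in K).
\end{equation}
\end{definition}

Both sides are linear in \(y,u\) and conjugate linear in \(x,v\), so \(\widehat w\) is well defined and depends linearly on \(w\).
The transform sends \(a\mapsto ras\) to \(a\mapsto r\Tr(sa)\).
Up to normalization, it is the correspondence in~\cite[Section~8.1]{Misawa2026} that turns the quantum Schur product into composition.
The second identity below is a form of Rains's MacWilliams identity for unitary weight enumerators~\cite{Rains1998}.

\begin{lemma}\label{lem:macwilliams}
We have \(\widehat I=J\) and \(\widehat{w_X}=w_Y\).
\end{lemma}

\begin{proof}
The first identity follows from
\[
\langle xy^\dagger,uv^\dagger\rangle
=(x^\dagger u)(v^\dagger y)
=\langle xu^\dagger,J(yv^\dagger)\rangle.
\]
For the second, fix orthonormal bases of \(X\) and \(Y\), and let \([x]\) be the coefficient matrix of \(x\in X\otimes Y\). Then
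\begin{equation}\label{eq:matrices}
(xy^\dagger)_X=[x][y]^\dagger,\qquad
(xy^\dagger)_Y=\bigl([y]^\dagger[x]\bigr)^{\mathsf T}.
\end{equation}
Cyclicity of the trace gives
\[
\langle(xy^\dagger)_X,(uv^\dagger)_X\rangle
=\Tr\bigl([x]^\dagger[u][v]^\dagger[y]\bigr)
=\langle(xu^\dagger)_Y,(yv^\dagger)_Y\rangle.
\qedhere
\]
\end{proof}

\subsection{Copositive certificates}

Put
\[
R^+:=\{w\in\End(A):\langle\chi,w(\chi)\rangle\ge0\quad(\chi\in A_+)\}.
\]
This is the positivity condition defining the cones \(R_a^+\) of~\cite[Section~3.3]{Misawa2026}, without restriction to a simple ideal.
Averaging over Gaussian vectors shows that it captures every quadratic inequality on positive operators of rank one.

\begin{proposition}\label{prop:gaussian}
For \(w\in\End(A)\),
\[
\langle xx^\dagger,w(xx^\dagger)\rangle\ge0\quad(x\in K)
\qquad\Longleftrightarrow\qquad
w+\widehat w\in R^+.
\]
\end{proposition}

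\begin{proof}
By \eqref{eq:transform}, the distribution of \(xx^\dagger\) takes the same value at \(w\) and \(\widehat w\).
This proves the implication from right to left.

For the other implication, write \(\chi\in A_+\) as \(\sum_ix_ix_i^\dagger\) with \(x_i\in K\).
Let \(g_i\) be independent standard complex Gaussian variables, and put \(\xi:=\sum_ig_ix_i\in K\).
Their fourth moments are
\[
\E\,\overline{g_i}g_jg_k\overline{g_\ell}
=\delta_{ij}\delta_{k\ell}+\delta_{ik}\delta_{j\ell}.
\]
Hence
\begin{align*}
0\le\E\langle\xi\xi^\dagger,w(\xi\xi^\dagger)\rangle
&=\sum_{i,k}\langle x_ix_i^\dagger,w(x_kx_k^\dagger)\rangle
+\sum_{i,j}\langle x_ix_j^\dagger,w(x_ix_j^\dagger)\rangle\\
&=\langle\chi,w(\chi)\rangle+\langle\chi,\widehat w(\chi)\rangle,
\end{align*}
where the last step applies \eqref{eq:transform} with \(x=u=x_i\) and \(y=v=x_j\).
\end{proof}

\begin{corollary}\label{cor:certificate}
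The minimum effective rank is
\[
\mu(K)=\max\{c\in\R:I+J-c(w_X+w_Y)\in R^+\}.
\]
In particular,
\begin{equation}\label{eq:positive}
\mu(K)\bigl(\|\chi_X\|_2^2+\|\chi_Y\|_2^2\bigr)
\le(\Tr\chi)^2+\Tr\chi^2
\qquad(\chi\in A_+).
\end{equation}
\end{corollary}

\begin{proof}
For \(w:=I-cw_X\), we have
\[
\langle xx^\dagger,w(xx^\dagger)\rangle=\|x\|^4-c\|(xx^\dagger)_X\|_2^2.
\]
This is nonnegative for every \(x\in K\) exactly when \(c\le\mu(K)\).
Lemma~\ref{lem:macwilliams} gives \(\widehat w=J-cw_Y\), and Proposition~\ref{prop:gaussian} applies.
\end{proof}

For \(K=X\otimes Y\), inequality \eqref{eq:positive} is the known subadditivity of the linear entropy; see~\cite{Audenaert2007}.
The off-diagonal blocks of a positive operator need not be positive, so we need a version without that hypothesis.
Inequality \eqref{eq:polar} below is the device by which norms of completely positive maps are reduced to positive inputs~\cite{Watrous2005,Audenaert2009}.

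\begin{theorem}\label{thm:operators}
Every \(a\in\End(K)\) satisfies
\[
\mu(K)\bigl(\|a_X\|_2^2+\|a_Y\|_2^2\bigr)\le\|a\|_1^2+\|a\|_2^2.
\]
\end{theorem}

\begin{proof}
Put \(\chi:=(aa^\dagger)^{1/2}\) and \(\chi':=(a^\dagger a)^{1/2}\).
The singular value decomposition gives vectors \(x_i,y_i\in K\) with
\[
a=\sum_ix_iy_i^\dagger,\qquad
\chi=\sum_ix_ix_i^\dagger,\qquad
\chi'=\sum_iy_iy_i^\dagger.
\]
Form the block rows \(L:=([x_1]\ [x_2]\ \cdots)\) and \(M:=([y_1]\ [y_2]\ \cdots)\).
By \eqref{eq:matrices}, we have \(a_X=LM^\dagger\), \(\chi_X=LL^\dagger\), and \(\chi'_X=MM^\dagger\).
Cauchy--Schwarz gives
\begin{equation}\label{eq:polar}
\|a_X\|_2^2=\Tr(L^\dagger LM^\dagger M)
\le\|\chi_X\|_2\|\chi'_X\|_2
\le\frac{\|\chi_X\|_2^2+\|\chi'_X\|_2^2}{2}.
\end{equation}
Exchanging the tensor factors gives the same inequality for \(Y\).
Add the two inequalities, and apply \eqref{eq:positive} to \(\chi\) and \(\chi'\).
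Each of these operators has trace \(\|a\|_1\) and Hilbert--Schmidt norm \(\|a\|_2\), which proves the assertion.
\end{proof}

\section{Antisymmetric subspaces}\label{sec:antisymmetric}

We apply Theorem~\ref{thm:operators} to the blocks of a marginal of a vector in \(\Lambda_d\otimes K\).
After summation, antisymmetry makes the two terms on the left equal and bounds the right-hand side by one.

Let \(d\ge2\), and let \(F\) exchange the factors of \(\C^d\otimes\C^d\). Put
\[
P:=\frac{1-F}2,\qquad
\Lambda_d:=\operatorname{im}P,\qquad
\alpha_d:=\binom d2^{-1}P.
\]
A Slater vector is a vector \((u\otimes v-v\otimes u)/\sqrt2\) with \(u,v\) orthonormal.
Its marginal has two nonzero eigenvalues, both equal to \(1/2\).

The bound on the right-hand side reduces to an inequality for weighted graphs without loops.

\begin{lemma}\label{lem:graph}
Let \(p_{ij}=p_{ji}\ge0\) for \(1\le i,j\le d\), with \(p_{ii}=0\) and \(\sum_{i,j}p_{ij}=1\). Put
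\[
p_i:=\sum_jp_{ij},\qquad
q_{ik}:=\sum_j\sqrt{p_{ij}p_{kj}}.
\]
Then
\[
\sum_{i,k}q_{ik}^2+\sum_ip_i^2\le1.
\]
If equality holds, then \(p_{ij}=p_{ji}=1/2\) for one pair \(i\ne j\).
\end{lemma}

\begin{proof}
Put \(s:=\sum_ip_i^2\) and \(t:=\sum_{i,k}p_{ik}^2\).
Since \(\sum_kp_{ik}^2\le p_i^2\), we have \(t\le s\).
The diagonal values are \(q_{ii}=p_i\).
For \(i\ne k\), the terms \(j=i\) and \(j=k\) of \(q_{ik}\) vanish, so Cauchy--Schwarz gives
\[
q_{ik}^2\le(p_i-p_{ik})(p_k-p_{ik}).
\]
Using \(\sum_{i\ne k}p_ip_k=1-s\) and \(\sum_{i\ne k}p_{ik}(p_i+p_k)=2s\), we obtain
\[
\sum_{i,k}q_{ik}^2+s
\le s+\bigl((1-s)-2s+t\bigr)+s
=1-s+t\le1.
\]

If equality holds, then \(t=s\), so each row and column of \((p_{ij})\) has at most one nonzero entry.
Thus \(q_{ik}=0\) for \(i\ne k\), and the equality becomes \(2s=1\).
Symmetry gives \(p_{ij}\le1/2\).
Together with \(\sum_{i,j}p_{ij}=1\) and \(t=1/2\), this forces every nonzero entry to equal \(1/2\).
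\end{proof}

We now prove equality in \eqref{eq:submultiplicative} when one factor is antisymmetric.
As in earlier work on multiplicativity at \(p=2\)~\cite{KR2004}, we begin by expanding the Hilbert--Schmidt norm in blocks.

\begin{theorem}\label{thm:main}
For every \(d\ge2\) and every bipartite subspace \(K\),
\[
\mu(\Lambda_d\otimes K)=2\mu(K).
\]
The optimal vectors of \(\Lambda_d\otimes K\) are exactly the products of a Slater vector and an optimal vector of \(K\).
\end{theorem}

\begin{proof}
The marginal of such a product has effective rank \(2\mu(K)\).
For the lower bound, let \(\psi\in\Lambda_d\otimes K\) be a unit vector.
Label the two copies of \(\C^d\) by \(1\) and \(2\), and let subscripts on \(\rho:=\psi\psi^\dagger\) list the factors that are kept.
We must show that
\begin{equation}\label{eq:goal}
2\mu(K)\Tr\rho_{1X}^2\le1.
\end{equation}

The state \(\rho\) is invariant under exchanging \(1\) and \(2\), and complementary marginals of a pure state have equal purity. Therefore
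\begin{equation}\label{eq:symmetry}
\begin{aligned}
\Tr\rho_{1Y}^2&=\Tr\rho_{2X}^2=\Tr\rho_{1X}^2,\\
\Tr\rho_{1XY}^2&=\Tr\rho_2^2=\Tr\rho_1^2.
\end{aligned}
\end{equation}
Choose an orthonormal eigenbasis \(e_1,\ldots,e_d\) of \(\rho_1\), and use it in both copies of \(\C^d\). Then
\[
\psi=\sum_{i,j}e_i\otimes e_j\otimes\psi_{ij},
\qquad\psi_{ij}=-\psi_{ji}\in K.
\]
The numbers \(p_{ij}:=\|\psi_{ij}\|^2\) satisfy the hypotheses of Lemma~\ref{lem:graph}.
In the notation of that lemma, the \(p_i\) are the diagonal entries of \(\rho_1\), and hence its eigenvalues.

Tracing out the factor \(2\) gives
\[
\rho_{1XY}=\sum_{i,k}e_ie_k^\dagger\otimes a^{ik},
\qquad
a^{ik}:=\sum_j\psi_{ij}\psi_{kj}^\dagger\in\End(K).
\]
The blocks of \(\rho_{1X}\) and \(\rho_{1Y}\) are \(a^{ik}_X\) and \(a^{ik}_Y\), so \eqref{eq:symmetry} becomes
\[
\sum_{i,k}\|a^{ik}_X\|_2^2=\sum_{i,k}\|a^{ik}_Y\|_2^2=\Tr\rho_{1X}^2,
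\qquad
\sum_{i,k}\|a^{ik}\|_2^2=\sum_ip_i^2.
\]
The triangle inequality gives
\[
\|a^{ik}\|_1\le\sum_j\|\psi_{ij}\|\|\psi_{kj}\|=q_{ik}.
\]
Apply Theorem~\ref{thm:operators} to every \(a^{ik}\) and sum. By Lemma~\ref{lem:graph},
\[
2\mu(K)\Tr\rho_{1X}^2
\le\sum_{i,k}\bigl(\|a^{ik}\|_1^2+\|a^{ik}\|_2^2\bigr)
\le\sum_{i,k}q_{ik}^2+\sum_ip_i^2\le1.
\]
This proves \eqref{eq:goal}.

If \(\psi\) is optimal, equality holds in Lemma~\ref{lem:graph}, so
\[
\psi=(e_i\otimes e_j-e_j\otimes e_i)\otimes\psi_{ij}
\]
for one pair \(i\ne j\).
Then \(\erk(\rho_{1X})=2\erk((\psi_{ij}\psi_{ij}^\dagger)_X)\), and \(\psi_{ij}\) is optimal in \(K\).
\end{proof}

\begin{corollary}\label{cor:powers}
Let \(d_1,\ldots,d_n\ge2\). Then
\[
\mu(\Lambda_{d_1}\otimes\cdots\otimes\Lambda_{d_n})=2^n.
\]
For \(0\le p\le2\), the marginal of every unit vector in this subspace has entropy \(S_p\ge n\), with equality if and only if the vector is a product of \(n\) Slater vectors.
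\end{corollary}

\begin{proof}
Induction from \(K=\C\otimes\C\) gives the value of \(\mu\) and the assertion for \(p=2\).
For \(p<2\), we have \(S_p\ge S_2\ge n\), so equality forces the vector to be optimal.
The marginal of a product of Slater vectors has \(2^n\) equal nonzero eigenvalues, and hence has \(S_p=n\).
\end{proof}

The following vector, from~\cite{VW2001,GHP2010}, shows that the range of \(p\) cannot be enlarged.

\begin{example}\label{ex:paired}
Take two copies \(X_j\otimes Y_j=\C^d\otimes\C^d\), with exchange operators \(F_j\) for \(j=1,2\).
Put \(\omega:=d^{-1/2}\sum_ie_i\otimes e_i\), and let \(\varphi\) be the product of \(\omega\in X_1\otimes X_2\) and \(\omega\in Y_1\otimes Y_2\).
Since \(F_1\varphi=F_2\varphi\) and \(\varphi^\dagger F_1\varphi=1/d\),
\begin{equation}\label{eq:paired}
(P\otimes P)\varphi=\frac{\varphi-F_1\varphi}2,
\qquad
\|(P\otimes P)\varphi\|^2=\frac{d-1}{2d}.
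\end{equation}
The coefficient matrix of \(\varphi-F_1\varphi\) is \(\omega\omega^\dagger-F/d\).
After normalization, its marginal has eigenvalue \((d-1)/(2d)\) once and eigenvalue \(1/(2d(d-1))\) with multiplicity \(d^2-1\).
For \(p>1\), the entropy \(S_p\) therefore tends to \(p/(p-1)\) as \(d\to\infty\).
The limit is less than two for \(p>2\).
At \(p=2\), these vectors approach the bound of Corollary~\ref{cor:powers} without approaching a product of Slater vectors.
\end{example}

\begin{remark}\label{rem:lp}
The program of~\cite[Section~IV]{CSW2012} retains only the positivity of \((\psi\psi^\dagger)^{\otimes2}\) and of its partial transpose.
It maximizes \(t^{\otimes n}\cdot\pi\) over probability vectors \(\pi\) on \(\{1,2,3\}^n\) with \(T_d^{\otimes n}\pi\ge0\), where
\[
t=\left(-1,\tfrac12,0\right),\qquad
\lim_{d\to\infty}T_d=
\begin{pmatrix}1&1&-1\\-2&1&0\\1&1&1\end{pmatrix}.
\]
For \(n=2\) and \(0\le x<1/3\), put weights \(x\) and \(1-x\) on \((1,1)\) and \((2,2)\).
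The limiting constraint values are \(1\) and \(1\pm3x\), so this vector is feasible for large \(d\).
Its objective \((1+3x)/4\) can be arbitrarily close to \(1/2\), whereas the largest purity is \(1/4\).
\end{remark}

\section{The cost of antisymmetric states}\label{sec:cost}

Corollary~\ref{cor:powers} solves Problem~\ref{prob:cost} and applies to every state with antisymmetric support.

\begin{theorem}\label{thm:cost}
Let \(d\ge2\), and let \(\rho\) be a state supported on \(\Lambda_d\). Then
\[
E_F(\rho^{\otimes n})\ge n\quad(n\ge1),\qquad E_C(\rho)\ge1.
\]
Equality holds whenever \(\rho\) is a mixture of Slater vectors. In particular,
\[
E_F(\alpha_d^{\otimes n})=n,\qquad E_C(\alpha_d)=1.
\]
\end{theorem}

\begin{proof}
The state \(\rho^{\otimes n}\) is supported on \(\Lambda_d^{\otimes n}\), so Proposition~\ref{prop:reduction} and Corollary~\ref{cor:powers} give \(E_F(\rho^{\otimes n})\ge n\).
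If \(\rho\) is a mixture of Slater vectors, the product decomposition of \(\rho^{\otimes n}\) attains this value.
The assertions on \(E_C\) follow from \eqref{eq:regularization}.
The Slater vectors formed from \(e_i,e_j\) with \(i<j\) are an orthonormal basis of \(\Lambda_d\), and \(\alpha_d\) is their uniform mixture.
\end{proof}

\subsection{Preparation below the cost}

A state has Schmidt number at most \(r\) if it is a mixture of vectors whose marginals have rank at most \(r\).
A state obtained by LOCC from \(m\) ebits has Schmidt number at most \(2^m\)~\cite{TH2000}.
For \(S\subseteq\{1,\ldots,n\}\), let \(P_S\) act on \((\C^d\otimes\C^d)^{\otimes n}\) as \(P\) on the pairs in \(S\) and as the identity on the other pairs.

\begin{lemma}\label{lem:overlap}
Every state \(\sigma\) of Schmidt number at most \(r\) satisfies
\[
\Tr(\sigma P_S)\le\sqrt r\,2^{-|S|/2}.
\]
\end{lemma}

\begin{proof}
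By linearity, assume that \(\sigma=xx^\dagger\) and \(P_Sx\ne0\).
Put \(\psi:=P_Sx/\|P_Sx\|\), and let \(\Pi\) be the projection onto the support of \(\sigma_X\), which has rank at most \(r\).
Since \(x=(\Pi\otimes1)x\),
\[
\Tr(\sigma P_S)=|\psi^\dagger x|^2
\le\|(\Pi\otimes1)\psi\|^2
=\Tr\bigl(\Pi(\psi\psi^\dagger)_X\bigr)
\le\sqrt r\,\|(\psi\psi^\dagger)_X\|_2.
\]
The image of \(P_S\) is the tensor product of \(\Lambda_d^{\otimes|S|}\) and a full bipartite space, for which \(\mu=1\).
Theorem~\ref{thm:main} gives \(\|(\psi\psi^\dagger)_X\|_2\le2^{-|S|/2}\).
\end{proof}

Let \(f_d(n,m)\) be the supremum of the fidelity \(\|\sigma^{1/2}(\alpha_d^{\otimes n})^{1/2}\|_1^2\) over states \(\sigma\) obtained by LOCC from \(m\) ebits.

\begin{theorem}\label{thm:fidelity}
For integers \(0\le m\le n\),
\[
f_d(n,m)\le2^{-(n-m)/2}.
\]
If \(n-m=2k\) is even, then
\[
\left(\frac{d-1}{2d}\right)^k\le f_d(n,m)\le2^{-k}.
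\]
\end{theorem}

\begin{proof}
Fidelity does not decrease under the measurement \(\{P^{\otimes n},1-P^{\otimes n}\}\), whose first outcome is certain for \(\alpha_d^{\otimes n}\).
It is therefore at most \(\Tr(\sigma P^{\otimes n})\), and Lemma~\ref{lem:overlap} gives the upper bound.

For the lower bound, convert the \(m\) ebits into Slater vectors by local isometries.
Fill the remaining \(2k\) pairs with \(k\) copies of the vector \(\varphi\) of Example~\ref{ex:paired}, which can be prepared locally.
Apply \(U_j\otimes U_j\) to the \(j\)-th pair, with independent Haar random unitaries \(U_j\).
The average state is a mixture of tensor products of normalized symmetric and antisymmetric projections, and these products have orthogonal supports.
Its fidelity with \(\alpha_d^{\otimes n}\) is thus the weight of \(\alpha_d^{\otimes n}\), which is the expectation of \(P^{\otimes n}\).
The averaging preserves this expectation, and \eqref{eq:paired} gives the stated value.
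\end{proof}

\subsection{Werner states}

Let \(\rho_{d,q}\) be the Werner state with \(\Tr(\rho_{d,q}P)=q\), and put
\[
D(q\|\theta):=q\log\frac q\theta+(1-q)\log\frac{1-q}{1-\theta}.
\]
The Chernoff argument for bounded product moments~\cite{PS1997} turns Lemma~\ref{lem:overlap} into a bound independent of \(d\), which tends to one as \(q\to1\).

\begin{corollary}\label{cor:werner}
For \(d\ge2\) and \(2^{-1/2}<q\le1\),
\[
E_C(\rho_{d,q})\ge2D(q\|2^{-1/2}).
\]
\end{corollary}

\begin{proof}
Put \(\theta:=2^{-1/2}\), and fix \(b\) with \(\theta<b<q\).
Measure \(\{P,1-P\}\) on each of \(n\) pairs, and let \(Z\) count the outcomes \(P\).
For a state \(\sigma\) obtained from \(m\) ebits and \(t\ge0\), Lemma~\ref{lem:overlap} gives
\[
\E(1+t)^Z=\sum_St^{|S|}\Tr(\sigma P_S)\le2^{m/2}(1+t\theta)^n.
\]
Markov's inequality with \(1+t=b(1-\theta)/(\theta(1-b))\) yields
\[
\Pr(Z\ge bn)\le2^{m/2-nD(b\|\theta)}.
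\]
For \(\rho_{d,q}^{\otimes n}\), this probability tends to one by the law of large numbers.
The same holds for states whose trace distance from \(\rho_{d,q}^{\otimes n}\) tends to zero.
Every achievable rate is therefore at least \(2D(b\|\theta)\), and we let \(b\) tend to \(q\).
\end{proof}

This bound does not determine the cost for \(q<1\).

\begin{prob}
Decide whether \(E_C(\rho_{d,q})=E_F(\rho_{d,q})\) for \(d\ge3\) and \(1/2<q<1\).
\end{prob}

\section{The antisymmetric channel}\label{sec:channel}

A channel is a completely positive trace-preserving map.
Every channel \(\Psi\) has the form \(\Psi(a)=(VaV^\dagger)_X\) for an isometry \(V\) into some \(X\otimes Y\), so our results on subspaces apply to channels.
Write \(S_p^{\min}(\Psi)\) for the minimum of \(S_p(\Psi(xx^\dagger))\) over unit vectors \(x\).
The classical capacity is~\cite{Holevo1998,SW1997}
\begin{equation}\label{eq:capacity}
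C(\Psi)=\lim_{n\to\infty}\frac1n\max
\Bigl(S_1\Bigl(\sum_i\lambda_i\tau_i\Bigr)-\sum_i\lambda_iS_1(\tau_i)\Bigr),
\end{equation}
where the maximum is over probability vectors \((\lambda_i)\) and outputs \(\tau_i=\Psi^{\otimes n}(x_ix_i^\dagger)\) of unit vectors.
The antisymmetric channel is
\[
\Phi_d:\End(\Lambda_d)\longrightarrow M_d(\C),\qquad\Phi_d(a):=a_X.
\]
The following theorem solves Problem~\ref{prob:renyi}.

\begin{theorem}\label{thm:channel}
For every \(d\ge2\) and every channel \(\Psi\),
\[
S_2^{\min}(\Phi_d\otimes\Psi)=1+S_2^{\min}(\Psi).
\]
The identity \(S_p^{\min}(\Phi_d^{\otimes n})=nS_p^{\min}(\Phi_d)\) holds for all \(d\) and \(n\) if and only if \(0\le p\le2\).
Moreover,
\[
C(\Phi_d)=\log\frac d2.
\]
\end{theorem}

\begin{proof}
With \(K:=\operatorname{im}V\), we have
\[
S_2^{\min}(\Psi)=\log\mu(K),\qquad
S_2^{\min}(\Phi_d\otimes\Psi)=\log\mu(\Lambda_d\otimes K).
\]
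The first assertion is thus Theorem~\ref{thm:main}.

The nonzero singular values of an antisymmetric matrix occur in pairs.
Every output of \(\Phi_d\) therefore has eigenvalues at most \(1/2\), and Slater vectors give \(S_p^{\min}(\Phi_d)=1\) for every \(p\).
Corollary~\ref{cor:powers} proves additivity for \(p\le2\).
For \(p>2\), it fails at \(n=2\) and large \(d\) by Example~\ref{ex:paired}, as shown in~\cite{GHP2010}.

In \eqref{eq:capacity} for \(\Phi_d\), the first entropy is at most \(n\log d\), and each \(S_1(\tau_i)\) is at least \(n\).
Hence \(C(\Phi_d)\le\log d-1\).
The uniform distribution on products of the basis Slater vectors has maximally mixed average output and attains this bound.
\end{proof}

For an arbitrary second channel, our proof applies only at \(p=2\).

\begin{prob}
Decide whether \(S_1^{\min}(\Phi_d\otimes\Psi)=1+S_1^{\min}(\Psi)\) for every channel \(\Psi\).
\end{prob}

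\begin{thebibliography}{99}

\bibitem{Audenaert2007}
K.~M.~R. Audenaert, \emph{Subadditivity of \(q\)-entropies for \(q>1\)}, J. Math. Phys. \textbf{48} (2007), 083507.

\bibitem{Audenaert2009}
K.~M.~R. Audenaert, \emph{A note on the \(p\to q\) norms of 2-positive maps}, Linear Algebra Appl. \textbf{430} (2009), 1436--1440.

\bibitem{BBPS1996}
C.~H. Bennett, H.~J. Bernstein, S.~Popescu, and B.~Schumacher, \emph{Concentrating partial entanglement by local operations}, Phys. Rev. A \textbf{53} (1996), 2046--2052.

\bibitem{BDSW1996}
C.~H. Bennett, D.~P. DiVincenzo, J.~A. Smolin, and W.~K. Wootters, \emph{Mixed-state entanglement and quantum error correction}, Phys. Rev. A \textbf{54} (1996), 3824--3851.

\bibitem{CSW2010}
M.~Christandl, N.~Schuch, and A.~Winter, \emph{Highly entangled states with almost no secrecy}, Phys. Rev. Lett. \textbf{104} (2010), 240405.

\bibitem{CSW2012}
M.~Christandl, N.~Schuch, and A.~Winter, \emph{Entanglement of the antisymmetric state}, Comm. Math. Phys. \textbf{311} (2012), 397--422, arXiv:0910.4151.

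\bibitem{Delsarte1973}
P.~Delsarte, \emph{An algebraic approach to the association schemes of coding theory}, Philips Res. Rep. Suppl. \textbf{10} (1973).

\bibitem{DongEtAl2026}
D.-D. Dong, X.-K. Song, L.~Ye, G.~Adesso, and D.~Wang, \emph{Entanglement cost of an arbitrary state of two qubits}, 2026, arXiv:2611.40180.

\bibitem{FGP2026}
J.~Fu, L.~Gao, and S.-J. Park, \emph{A solution to 2-copy distillability of Werner states}, 2026, arXiv:2607.21367.

\bibitem{Gromada2024}
D.~Gromada, \emph{Quantum association schemes}, arXiv preprint, 2024.

\bibitem{GHP2010}
A.~Grudka, M.~Horodecki, and {\L}.~Pankowski, \emph{Constructive counterexamples to additivity of minimum output R\'enyi entropy of quantum channels for all \(p>2\)}, J. Phys. A \textbf{43} (2010), 425304, arXiv:0911.2515.

\bibitem{Hastings2009}
M.~B. Hastings, \emph{Superadditivity of communication capacity using entangled inputs}, Nature Phys. \textbf{5} (2009), 255--257.

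\bibitem{HHT2001}
P.~M. Hayden, M.~Horodecki, and B.~M. Terhal, \emph{The asymptotic entanglement cost of preparing a quantum state}, J. Phys. A \textbf{34} (2001), 6891--6898.

\bibitem{Holevo1998}
A.~S. Holevo, \emph{The capacity of the quantum channel with general signal states}, IEEE Trans. Inform. Theory \textbf{44} (1998), 269--273.

\bibitem{KR2004}
C.~King and M.~B. Ruskai, \emph{Comments on multiplicativity of maximal \(p\)-norms when \(p=2\)}, Quantum Inf. Comput. \textbf{4} (2004), 500--512.

\bibitem{LLNW2026}
D.~Leung, B.~Lovitz, I.~Nechita, and P.~Wu, \emph{Counterexamples to additivity of minimum output \(p\)-R\'enyi entropy of quantum channels for all \(p\ge0\)}, 2026, arXiv:2607.15210.

\bibitem{MY2004}
K.~Matsumoto and F.~Yura, \emph{Entanglement cost of antisymmetric states and additivity of capacity of some quantum channels}, J. Phys. A \textbf{37} (2004), L167--L171.

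\bibitem{Misawa2026}
R.~Misawa, \emph{Quantizing Delsarte theory}, arXiv preprint, October 2026.

\bibitem{PS1997}
A.~Panconesi and A.~Srinivasan, \emph{Randomized distributed edge coloring via an extension of the Chernoff--Hoeffding bounds}, SIAM J. Comput. \textbf{26} (1997), 350--368.

\bibitem{Rains1998}
E.~M. Rains, \emph{Quantum weight enumerators}, IEEE Trans. Inform. Theory \textbf{44} (1998), 1388--1394.

\bibitem{SW1997}
B.~Schumacher and M.~D. Westmoreland, \emph{Sending classical information via noisy quantum channels}, Phys. Rev. A \textbf{56} (1997), 131--138.

\bibitem{Shimono2006}
T.~Shimono, \emph{Analysis of the entanglement cost and calculation of the Holevo capacity}, 2006, arXiv:quant-ph/0610178.

\bibitem{Shor2004}
P.~W. Shor, \emph{Equivalence of additivity questions in quantum information theory}, Comm. Math. Phys. \textbf{246} (2004), 453--472.

\bibitem{TH2000}
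B.~M. Terhal and P.~Horodecki, \emph{Schmidt number for density matrices}, Phys. Rev. A \textbf{61} (2000), 040301.

\bibitem{VDC2002}
G.~Vidal, W.~D\"ur, and J.~I. Cirac, \emph{Entanglement cost of bipartite mixed states}, Phys. Rev. Lett. \textbf{89} (2002), 027901.

\bibitem{VW2001}
K.~G.~H. Vollbrecht and R.~F. Werner, \emph{Entanglement measures under symmetry}, Phys. Rev. A \textbf{64} (2001), 062307.

\bibitem{Watrous2005}
J.~Watrous, \emph{Notes on super-operator norms induced by Schatten norms}, Quantum Inf. Comput. \textbf{5} (2005), 58--68.

\bibitem{Werner1989}
R.~F. Werner, \emph{Quantum states with Einstein--Podolsky--Rosen correlations admitting a hidden-variable model}, Phys. Rev. A \textbf{40} (1989), 4277--4281.

\bibitem{Yura2003}
F.~Yura, \emph{Entanglement cost of three-level antisymmetric states}, J. Phys. A \textbf{36} (2003), L237--L242.

\end{thebibliography}

\end{document}
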